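\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bO}{\mathbf{0}}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[Singularities with bounded mean curvature]{Singularities with bounded mean curvature for embedded hypersurfaces in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
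We show that in every dimension $n\ge 3$ a closed embedded hypersurface moving by mean curvature in a smooth Riemannian manifold can become singular while its mean curvature stays bounded. The ambient metric is an arbitrarily small, compactly supported perturbation of the Euclidean metric on $\R^{n+1}$. The tangent flow is a static minimal cone with an isolated singularity, which is unstable if $n\le 6$. This answers the Riemannian extension problem in the negative in the dimensions $3\le n\le 6$. We also construct such singularities in a ball with the exact Euclidean metric.
\end{abstract}
\maketitle

\section{Introduction}

Let $(N^{n+1},g)$ be a smooth Riemannian manifold, and let $M_t=F(M^n,t)$, $t\in[0,T)$, be closed embedded hypersurfaces which solve
\[
\Big(\frac{\partial}{\partial t}F\Big)^\perp=-H\,\nu .
\]
If $T<\infty$ is the first singular time, then the second fundamental form $A$ is unbounded as $t\to T$, by Huisken \cite{Hu}. The \emph{extension problem} asks whether the speed $H$ has to be unbounded as well.

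This is a question about which singularities exist. Recall that a \emph{limit flow} at a singular point $(p,T)$ is a limit of parabolic blow ups about points converging to $(p,T)$, and that it is a \emph{tangent flow} if all of these points are $(p,T)$. The best understood singularities are the neckpinches, whose tangent flow is a round shrinking cylinder. They have mean convex neighborhoods by Choi, Haslhofer, Hershkovits and White \cite{CHHW}, and Schulze and Sesum \cite{SS} showed that the nondegenerate ones are stable. Together with round points these are the only singularities of generic surfaces in $\R^3$, by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}. At all such points $H$ blows up. If $H$ stays bounded, then every limit flow has zero mean curvature, and the tangent flows are minimal cones.

For surfaces this does not happen. Li and Wang \cite{LW} solved the extension problem for closed embedded surfaces in $\R^3$. Ilmanen \cite{Il} had shown that their tangent flows have smooth support, and Bamler and Kleiner \cite{BK} proved that these have multiplicity one and that no nontrivial minimal surface is a limit flow. As is pointed out in \cite{BK}, those arguments carry over to Riemannian three-manifolds. For $n\ge 7$, on the other hand, Vel\'azquez \cite{Ve} constructed singularities modelled on Simons cones, see also \cite{GS}, and Stolarski \cite{St} proved that some of them have bounded mean curvature.

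The constructions for $n\ge7$ use the stability of the cone. For $3\le n\le 6$ every nonflat minimal hypercone with an isolated singularity is unstable, and the extension problem for embedded hypersurfaces has remained open. The known results in this range are positive ones. For instance, $H$ blows up at Type I singularities, by Le and Sesum \cite{LS}, and also if the Morse index stays bounded, by Han \cite{Ha}. See \cite{HW} for related work under a bound on the total curvature.

Our goal is to show that unstable cones do occur, and that in Riemannian manifolds the extension problem has a negative answer as soon as $n\ge 3$. We work with the minimal cone
\[
\calC=\big\{(x,y)\in\R^2\times\R^{n-1}\ :\ |y|=\sqrt{n-2}\,|x|\big\},
\]
which for $n=3$ is the cone over the Clifford torus.

\begin{theorem}\label{thm-main1}
Let $n\ge3$, $k\in\mathbb N$ and $\varepsilon>0$. There are a smooth metric $g$ on $\R^{n+1}$, Euclidean outside a compact set and with $\|g-g_{\mathrm{Eucl}}\|_{C^k}<\varepsilon$, and a smooth mean curvature flow $\{M_t\}_{t\in[0,T)}$, $T<\infty$, of closed embedded hypersurfaces in $(\R^{n+1},g)$, such that the following hold.
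\begin{enumerate}
\item[$(i)$] $\sup_{t\in[0,T)}\max_{M_t}|H|<\infty$.
\item[$(ii)$] The origin is the only singular point at time $T$, and for some constants $C,\Lambda>0$,
\[
C^{-1}e^{\Lambda/(T-t)}\le\max_{M_t}|A|\le C\,e^{\Lambda/(T-t)} .
\]
\item[$(iii)$] The tangent flow at $(\bO,T)$ is the static cone $\calC$ with multiplicity one. A smooth, complete, nonflat minimal hypersurface is a limit flow at $(\bO,T)$.
\end{enumerate}
\end{theorem}

The metric does not depend on time, and it is Euclidean to infinite order at the singular point. The hypersurfaces are diffeomorphic to $S^2\times S^{n-2}$. Only a bounded part of $\R^{n+1}$ is used, so the example can be placed in any manifold of dimension $n+1$.

Ilmanen conjectured that the time slices of a tangent flow of embedded hypersurfaces have a singular set of dimension at most $n-3$, see \cite{Il,CM}. Theorem \ref{thm-main1} shows that his regularity theorem for surfaces has no analogue in Riemannian four-manifolds. It also shows that in Riemannian manifolds the conjectured bound cannot be lowered in any dimension.

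\begin{corollary}\label{cor-sharp}
For every $n\ge3$ there is a mean curvature flow of closed embedded hypersurfaces in a closed Riemannian $(n+1)$-manifold which has, at the first singular time, a multiplicity one tangent flow whose time slices have a singular set of dimension $n-3$.
\end{corollary}

The next result shows that the change of metric is needed only to close up the hypersurface.

\begin{theorem}\label{thm-main2}
Let $n\ge3$, and let $B$ be the open unit ball in Euclidean $\R^{n+1}$. There is a smooth, properly embedded mean curvature flow $\{M_t\}_{t\in[0,T)}$ in $B$, $T<\infty$, with $\sup_{M_t}|H|\to0$ as $t\to T$, which extends smoothly to $t=T$ in $B\setminus\{\bO\}$, and whose tangent flow at $(\bO,T)$ is the static cone $\calC$ with multiplicity one.
\end{theorem}

\begin{remark}
We do not settle the extension problem for closed embedded hypersurfaces in Euclidean space with $3\le n\le6$, and our metrics are not real analytic. The two theorems show that a positive solution of that problem can neither be local, nor be insensitive to small smooth changes of the ambient metric.
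\end{remark}

Let us describe the proof of Theorem \ref{thm-main1}. Near the singular point $M_t$ is close to a smooth minimal hypersurface asymptotic to $\calC$, scaled by a factor $a(t)\to0$. At distance $r\gg a$ this hypersurface differs from the cone by roughly $\re(c\,a^{1-\gamma}r^\gamma)$, and the exponent $\gamma$ is not real if $n\le6$. So one cannot make $a^{1-\gamma}$ an integer power of $T-t$, as in \cite{Ve}. It is still a smooth function of time if $a$ vanishes to infinite order at $T$. With such an $a$ we solve the Euclidean equation up to an error which vanishes to infinite order at the singular point.

It remains to absorb this error into a static metric. Absorbing errors into the metric is an idea we take from Simon \cite{Si} and Tsiamis \cite{Ts}. It is natural for the mean convex flows of \cite{Ts}, which pass through each point at most once. The rescalings of our minimal hypersurface oscillate about the cone, and they pass through points of the cone infinitely often. We therefore let the whole configuration travel with unit speed. Then each point is passed at most twice, and the projection of the spacetime track to space has only fold singularities. Two free functions in the metric are enough to correct both passages, and they are found from a linear transport equation.

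For Theorem \ref{thm-main2} we prescribe $a(t)$ and solve the flow equation sideways, starting from the axis. This is a nonlinear version of Tychonoff's construction \cite{Ty}. Local solutions of Tychonoff type were used at cylindrical singularities by Huang and Zhao \cite{HZ}.

The paper is organized as follows. In Section \ref{sec-cone} we study the minimal hypersurface and its Jacobi operator. In Section \ref{sec-approx} we construct the approximate solution. In Section \ref{sec-metric} we correct the metric and prove Theorem \ref{thm-main1} and Corollary \ref{cor-sharp}. Theorem \ref{thm-main2} is proved in Section \ref{sec-local}.

\section{A smoothing of the cone and its Jacobi operator}\label{sec-cone}

We set $d=n-2\ge1$ and $\kappa=\sqrt d$. For $(x,y)\in\R^2\times\R^{d+1}$ we write $r=|x|$ and $\rho=|y|$, and $D$ denotes differentiation in $x$. The hypersurfaces $\{\rho=u(x,t)\}$ move by Euclidean mean curvature flow if and only if $u_t=Q[u]$, where
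\[
Q[u]=\Delta u-\frac{D^2u(Du,Du)}{1+|Du|^2}-\frac du .
\]
The cone $\calC$ corresponds to $u=\kappa r$. The following smoothing is well known, see \cite{ABPRS}. We include the short argument.

\begin{lemma}\label{lemma-U}
There is a smooth radial function $U=U(\xi)$ on $\R^2$ with $Q[U]=0$, $U(0)=1$, $U''(0)>0$ and $U'>0$ for $\xi>0$. For some $c>0$ and all $i\ge0$ it satisfies $(\xi\partial_\xi)^i(U-\kappa\xi)=O(\xi^{-c})$ as $\xi\to\infty$.
\end{lemma}

\begin{proof}
The equation $U''/(1+U'^2)+U'/\xi=d/U$ has a smooth even solution near $0$ with $U(0)=1$ and $U''(0)=d/2$. We continue its graph as a curve in the open quadrant. Let $\vartheta$ be the polar angle, $\theta$ the angle of the tangent, and $\psi=\theta-\vartheta$. A dot denotes the derivative by arclength, multiplied by the distance to the origin. Then $\dot\theta=d\cos\theta/\sin\vartheta-\sin\theta/\cos\vartheta$, so $\theta$ stays in $(0,\pi/2)$, and
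\[
\dot\vartheta=\sin\psi,\qquad \dot\psi=(d\cot\vartheta-\tan\vartheta)\cos\psi-n\sin\psi .
\]
The function $J=\cos\vartheta\,\sin^d\vartheta\,\cos\psi$ is positive near the start of the curve and satisfies $\dot J=n\cos\vartheta\,\sin^d\vartheta\,\sin^2\psi$. Hence the trajectory stays in a compact subset of $(0,\frac\pi2)\times(-\frac\pi2,\frac\pi2)$ and converges to the equilibrium $\tan\vartheta=\kappa$, $\psi=0$. The eigenvalues of the linearization there are the roots of
\begin{equation}\label{eq-char}
\lambda^2+n\lambda+2(n-1)=0 .
\end{equation}
They are distinct and have real part less than $-1$. Thus $U/\xi-\kappa$ and $U'-\kappa$ are $O(\xi^{-1-c})$. The higher derivatives are estimated from the equation.
\end{proof}

In Sections \ref{sec-cone}--\ref{sec-metric} the singular time is $t=0$. Let $a(t)=e^{1/t}$ for $t<0$ and $a(t)=0$ for $t\ge0$, and set
\[
u_0(x,t)=\begin{cases}a\,U(r/a),&t<0,\\ \kappa r,&t\ge0,\end{cases}\qquad\quad R(x,t)=(r^2+a^2)^{1/2}.
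\]
Positive times will play only an auxiliary role. We work on
\[
\calD=\{(x,t)\ :\ |x|<1,\ |t|<1,\ R>0\}.
\]
For $t<0$ we have $\partial_t=-t^{-2}a\partial_a$ and $(a\partial_a)^ju_0=a\,(1-\xi\partial_\xi)^jU$. Since $1-\xi\partial_\xi$ annihilates $\kappa\xi$, Lemma \ref{lemma-U} gives $u_0\ge cR$ and
\begin{equation}\label{eq-u0}
|D^iu_0|\le C_iR^{1-i},\qquad |D^i\partial_t^ju_0|\le C_{ij}\,a\,|t|^{-2j}R^{-i}\quad(j\ge1).
\end{equation}
In particular $u_0$ is smooth on $\calD$, and for $x\ne0$ it agrees with $\kappa r$ to infinite order at $t=0$.

\begin{definition}
A smooth function $f$ on $\calD$ belongs to $\calA^k$ if for all $i,j\ge0$ and $\epsilon>0$ there is a constant $C$ with
\[
|D^i\partial_t^jf|\le CR^{k-i-\epsilon}.
\]
We set $\calA^\infty=\bigcap_k\calA^k$. We say that $f$ has {\bf finite type} if it is a finite sum of terms $f_\ell(r,t)e^{\mathrm{i}\ell\alpha}$, where $\alpha$ is the polar angle of $x$.
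\end{definition}

We have $\calA^k\calA^l\subset\calA^{k+l}$, $D\calA^k\subset\calA^{k-1}$ and $\partial_t\calA^k\subset\calA^k$. A smooth function of bounded elements of $\calA^0$ is in $\calA^0$. Since $a|t|^{-2j}\le Ca^{1-\epsilon}\le CR^{1-\epsilon}$ for $\epsilon\in(0,1)$, the functions $u_0$ and $R$ are in $\calA^1$, and their reciprocals are in $\calA^{-1}$.

Let $L$ be the linearization of $Q$ at $u_0$. It is uniformly elliptic, and its coefficients of order two, one and zero are in $\calA^0$, $\calA^{-1}$ and $\calA^{-2}$. In polar coordinates,
\[
Lw=\Big(\frac{w_r}{1+(\partial_ru_0)^2}\Big)_r+\frac{w_r}{r}+\frac{w_{\alpha\alpha}}{r^2}+\frac{d}{u_0^2}\,w .
\]

\begin{proposition}\label{prop-linear}
Let $k\ge2$, and let $f\in\calA^{k-2}$ have finite type. Then there is a $w\in\calA^k$ of finite type with $Lw-f\in\calA^\infty$.
\end{proposition}

\begin{proof}
It suffices to solve $Lw=f$ on $\{r\le1/2\}$ with the estimates of $\calA^k$, and then to multiply by a radial cutoff. We may consider a single mode $f(r,t)e^{\mathrm{i}\ell\alpha}$ with $\ell\ge0$. For $t\ge0$ the homogeneous solutions are $r^{\gamma_\pm}$, where $\gamma_\pm$ are the two distinct roots of
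\[
\gamma(\gamma+d)=(d+1)(\ell^2-1),\qquad \re\gamma_-\le\re\gamma_+ .
\]
We distinguish Case I, $\re\gamma_+<k$, and Case II, $\gamma_+\ge k$. In Case II we have $\ell\ge2$. Let $\beta\in(k-1,k)$, with $\beta>\re\gamma_+$ in Case I. We normalize the solution $w(r,t)$ at each time as follows.
\begin{itemize}
\item[(I)] As $r\to0$ we require $w=o(r^\ell)$ if $t<0$, and $w=O(r^\beta)$ if $t\ge0$.
\item[(II)] We require that $w$ is bounded and vanishes at $r=1/2$.
\end{itemize}

\begin{claim}\label{claim-ode}
Fix $t$. Assume that $|f|\le R^{\beta-2}$, and also that $|f|\le a^{\beta-2}(r/a)^\ell$ for $r\le a$. Then there is a unique normalized solution, and $|w|\le CR^\beta$ with $C$ independent of $t$.
\end{claim}

For $t\ge0$ this follows by variation of constants. For $t<0$ we use the variable $\xi=r/a\le\xi_1:=1/(2a)$. After dividing by $a^\beta$ we have to solve
\[
\calL w:=\frac1\omega\Big(\frac{\omega\,w'}{1+U'^2}\Big)'+\Big(\frac d{U^2}-\frac{\ell^2}{\xi^2}\Big)w=\tilde f,\qquad \frac{\omega'}{\omega}=\frac{1+U'^2}{\xi},
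\]
where $|\tilde f|\le C\xi^\ell$ for $\xi\le1$ and $|\tilde f|\le C\xi^{\beta-2}$ for $\xi\ge1$, and we have to show that $|w|\le C(1+\xi)^\beta$. The weight $\omega$ is comparable to $\xi$ for $\xi\le 1$ and to $\xi^{1+d}$ for $\xi\ge1$. By Lemma \ref{lemma-U}, the coefficients of $\xi^2\calL$ converge exponentially in the variable $\log\xi$. So the homogeneous equation has a basis of solutions asymptotic to $\xi^{\gamma_\pm}$ at infinity.

Let $w_+$ be the homogeneous solution asymptotic to $\xi^\ell$ at $0$. Let $w_-$ be another one with $\omega(w_+'w_--w_+w_-')=1+U'^2$. At $0$ it is $O(\xi^{-\ell})$, or $O(|\log\xi|)$ if $\ell=0$. In Case I the normalized solution is
\[
w=w_+\int_0^\xi w_-\tilde f\omega-w_-\int_0^\xi w_+\tilde f\omega .
\]
It is bounded in $C^1([0,1])$. Variation of constants on $[1,\xi]$ then gives
\[
|w(\xi)|\le C\xi^{\re\gamma_+}+C\int_1^\xi(\xi/s)^{\re\gamma_+}s^{\beta-1}\,ds\le C\xi^\beta .
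\]

In Case II we use that $U'>0$ solves the homogeneous equation for $\ell=1$, by translation invariance. Thus $\calL U'<0$ for $\ell\ge2$, and the quotient $w_+/U'$ satisfies the maximum principle. Since it tends to zero at $0$, it can neither have a zero nor tend to zero at infinity. Hence $w_+$ is positive, and comparable to $\xi^{\gamma_+}$ for $\xi\ge1$. This gives uniqueness, and it allows us to choose $w_-=O(\xi^{\gamma_-})$ at infinity. Since $\gamma_++\gamma_-=-d$ and $\gamma_-<\beta<\gamma_+$, the solution
\[
\hat w=-w_+\int_\xi^{\xi_1}w_-\tilde f\omega-w_-\int_0^\xi w_+\tilde f\omega
\]
satisfies $|\hat w|\le C(1+\xi)^\beta$. The same bound holds for $w=\hat w-\hat w(\xi_1)w_+/w_+(\xi_1)$. This proves the claim.

A smooth function of the form $f(r)e^{\mathrm{i}\ell\alpha}$ vanishes to order $\ell$ at the origin. So the hypotheses of the claim follow, up to a constant, from the bounds on the $x$-derivatives of $f$. For $t<0$ the bounded solution $we^{\mathrm{i}\ell\alpha}$ is smooth across $x=0$. Its $x$-derivatives of order $i$ are $O(R^{\beta-i})$, by interior elliptic estimates at scale $a$ where $r\le a$, and by the ordinary differential equation where $r\ge a$.

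On each of the intervals $t<0$ and $t\ge0$ the solution depends smoothly on $t$, and $\partial_t^jw$ is the normalized solution of
\begin{equation}\label{eq-dt}
L\,\partial_t^jw=\partial_t^jf-\sum_{i=1}^j\binom ji(\partial_t^iL)\,\partial_t^{j-i}w .
\end{equation}
Since $\beta$ can be arbitrarily close to $k$, induction on $j$ yields all the estimates of $\calA^k$. These estimates show that for $x\neq0$ each $\partial_t^jw$ has a limit as $t\uparrow0$. The limit is $O(r^\beta)$, and in Case II it vanishes at $r=1/2$. It solves \eqref{eq-dt} at $t=0$, where $\partial_t^iL=0$. By uniqueness it equals the derivative from the right. Thus $w$ is smooth across $t=0$.
\end{proof}

\section{A travelling approximate solution}\label{sec-approx}

Let $\be=(1,0)\in\R^2$. The hypersurfaces $\{\rho=u(x-t\be,t)\}$ move by Euclidean mean curvature flow if and only if
\[
\calP[u]:=Q[u]+\partial_1u-\partial_tu=0 .
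\]
In the classes $\calA^k$ the last two terms are of lower order. This allows us to solve the equation to infinite order.

\begin{proposition}\label{prop-formal}
For every small $\varepsilon_0>0$ there is a $w\in\calA^2$, supported in $\{R\le1/8\}$, such that $\calP[u_0+w]\in\calA^\infty$ and
\begin{equation}\label{eq-small}
|D^i\partial_t^jw|\le\varepsilon_0R^{3/2-i}\qquad\text{for } i+j\le2 .
\end{equation}
\end{proposition}

\begin{proof}
We construct $w_k\in\calA^k$, $k\ge2$, of finite type and supported in $\{R\le 2^{-k-1}\}$, such that $v_k=u_0+w_2+\dots+w_k$ satisfies $\calP[v_k]\in\calA^{k-1}$ and
\begin{equation}\label{eq-borel}
|D^i\partial_t^jw_k|\le2^{-k}\varepsilon_0R^{k-1/2-i}\qquad\text{for } i+j\le k .
\end{equation}
The induction starts with $v_1=u_0$, for which $\calP[u_0]=\partial_1u_0-\partial_tu_0\in\calA^0$.

Suppose that $v_k=u_0+W$ has been found. The quantity $R\,Q[u]$ is a smooth function of $(u/R,Du,RD^2u)$. The triple $(W/R,DW,RD^2W)$ is in $\calA^1$, and it is small by \eqref{eq-borel}. So $Q[u_0+W]$ differs from its Taylor polynomial of degree $k$ in $W$ by an element of $\calA^k$. The Taylor polynomial has finite type, because $W$ has finite type, $u_0$ is radial and $Q$ commutes with rotations. Hence $\calP[v_k]-f\in\calA^k$ for some $f\in\calA^{k-1}$ of finite type.

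By Proposition \ref{prop-linear} there is a $\tilde w\in\calA^{k+1}$ of finite type with $L\tilde w+f\in\calA^\infty$. Let $\chi$ be a cutoff function on $\R$ which is equal to $1$ on $[-1,1]$, and set $w_{k+1}=\chi(R/\delta)\tilde w$. The functions $\chi(R/\delta)$ are bounded in $\calA^0$ uniformly in $\delta$. So for small $\delta$ the function $w_{k+1}$ has the required support and satisfies \eqref{eq-borel}. Moreover $w_{k+1}-\tilde w\in\calA^\infty$. The three terms
\[
Q[v_{k+1}]-Q[v_k]-Lw_{k+1},\qquad \partial_1w_{k+1},\qquad\partial_tw_{k+1}
\]
are in $\calA^k$. Therefore $\calP[v_{k+1}]\in\calA^k$, which completes the induction.

The sum $w=\sum_{k\ge2}w_k$ is locally finite on $\calD$ and satisfies \eqref{eq-small}. By \eqref{eq-borel} we have $u_0+w-v_k\in\calA^{k+1}$. Thus $\calP[u_0+w]\in\calA^{k-1}$ for every $k$.
\end{proof}

We now close up this family. Let $\R^3_+=\{X=(x,\rho):\rho>0\}$. A surface in $\R^3_+$ \emph{lifts} to the hypersurface of all $(x,y)$ for which $(x,|y|)$ lies on it. Let $u$ be equal to $u_0+w$ for $r\le1/4$ and to $\kappa r$ for $r\ge1/2$, and interpolate between $u_0$ and $\kappa r$ with a fixed radial cutoff. Choose a smooth function $P$ with $P(\rho)=\rho^2$ for $\rho\le\frac32\kappa$, $P>0$ on $(0,2\kappa)$, $P(2\kappa)=0$ and $P'(2\kappa)<0$. For small $|t|$ define
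\[
S_t=\{\rho=u(x-t\be,t),\ \rho\le\kappa\}\ \cup\ \{d\,|x-t\be|^2=P(\rho),\ \kappa\le\rho\le2\kappa\}.
\]
For $t<0$ this is a smooth embedded two-sphere in $\R^3_+$. The surface $S_0$ touches $\{\rho=0\}$ only at the origin, and inside $\R^3_+$ the family is smooth across $t=0$. The normal velocity of $S_t$ is bounded. From now on $\nabla$ is the gradient in $X$.

\begin{lemma}\label{lemma-outer-fold}
If $\varepsilon_0$ is small, then the family $S_t\cap\R^3_+$ has a smooth defining function $F(X,t)$ with $\nabla F\ne0$ and the following property. At every point of
\[
\Gamma=\{X\in S_0\cap\R^3_+\ :\ F_t(X,0)=0\}
\]
we have $F_{tt}>0$, and $\nabla F$ and $\nabla F_t$ are linearly independent.
\end{lemma}

\begin{proof}
Take $F=u(x-t\be,t)^2-\rho^2$ near the first part of $S_t$ and $F=d|x-t\be|^2-P(\rho)$ near the second. These agree near $\rho=\kappa$. Outside the support of $w$, the function $F$ agrees with the second formula to infinite order at $t=0$. There $\Gamma$ is given by $x_1=0$, and on it $F_{tt}=2d$ and $\nabla F_t=-2d\,\be\perp\nabla F$. On the support of $w$, \eqref{eq-small} gives $F_{tt}=2d+O(\varepsilon_0)$ and $\nabla F_t=-2d\,\be+O(\varepsilon_0)$ at $t=0$. Here $\partial_\rho F_t=0$, while $\partial_\rho F\ne0$.
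\end{proof}

We fix such an $\varepsilon_0$.

\section{Correcting the ambient metric}\label{sec-metric}

We call a smooth function on the closure of $\R^3_+$ \emph{flat} if it vanishes to infinite order along $\{\rho=0\}$. For flat, compactly supported functions $\mu>-1$ and $\phi$ consider the metric
\begin{equation}\label{eq-metric}
g=(1+\mu)(|\mathrm dx|^2+\mathrm d\rho^2)+\Big(\frac{e^\phi}{1+\mu}\Big)^{2/d}\rho^2g_{S^d}.
\end{equation}
The Cartesian coefficients of $\mathrm d\rho^2$ and $\rho^2g_{S^d}$ are homogeneous of degree zero in $y$. So $g$ is a smooth metric on $\R^{n+1}$. It is Euclidean outside a compact set, and Euclidean to infinite order along $\{y=0\}$.

Let $\nu$, $V$ and $H=\operatorname{div}\nu$ be the Euclidean unit normal, normal velocity and mean curvature of the lift of $S_t$. With respect to $g$, its area element is multiplied by $e^\phi$ and lengths in the normal direction by $(1+\mu)^{1/2}$. Its normal velocity is therefore $(1+\mu)^{1/2}V$, and its mean curvature is $(1+\mu)^{-1/2}(H+\partial_\nu\phi)$. If $F$ is any local defining function, we may take $\nu=\nabla F/|\nabla F|$ and $V=-F_t/|\nabla F|$. Thus the lift of $S_t$ is a mean curvature flow in $g$ if and only if
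\begin{equation}\label{eq-main}
\mu\,F_t-\nabla F\cdot\nabla\phi=E\quad\text{on }\{F=0\},\qquad\text{where } E=|\nabla F|H-F_t .
\end{equation}
This equation is linear in $(\mu,\phi)$ and does not depend on the choice of $F$. The difficulty is that $\mu$ and $\phi$ may not depend on $t$. We use the following form of Whitney's theorem on even functions.

\begin{lemma}\label{lemma-division}
Let $B\subset\R^3$ be a ball and $I$ a compact interval, and let $F$ be smooth on $B\times I$, with bounded derivatives and $F_{tt}\ge c>0$. If $|F|+|F_t|\le c_1$ at the center of $B\times I$, then there is a concentric ball $B'$ with the following properties.
\begin{enumerate}
\item[$(i)$] For $X\in B'$ the function $F(X,\cdot)$ has an interior minimum in $I$ and is positive at the endpoints.
\item[$(ii)$] There are linear maps $G\mapsto G_0$ and $G\mapsto G_1$ from $C^\infty(B\times I)$ to $C^\infty(B')$ such that
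\[
G=G_0+F_t\,G_1\quad\text{on }\{F=0\}\cap(B'\times I).
\]
For every $k$ there are $k'$ and $C$ with $\|G_0\|_{C^k}+\|G_1\|_{C^k}\le C\|G\|_{C^{k'}}$.
\end{enumerate}
The constants $c_1$ and $C$ and the radius of $B'$ depend only on $c$, the sizes of $B$ and $I$, and the bounds for the derivatives of $F$ (and $C$ also on $k$).
\end{lemma}

\begin{proof}
Part $(i)$ follows from uniform convexity. Let $t_*(X)$ be the minimum point and $-m(X)$ the minimum value. Then $F=\eta^2-m(X)$, where
\[
\eta=(t-t_*)\Big(\int_0^1(1-s)F_{tt}\big(X,t_*+s(t-t_*)\big)\,ds\Big)^{1/2}.
\]
We can use $(X,\eta)$ as coordinates on a definite range $|\eta|\le\eta_0$. This range contains $\{F=0\}$, because $|m|$ is small. By \cite{Wh} we have $G=G^e(X,\eta^2)+\eta\,G^o(X,\eta^2)$, where $G^e(X,s)$ and $G^o(X,s)$ are smooth for $s\ge0$. Their derivatives are controlled by those of $G$, as one sees by iterating the identity $\eta^{-1}f'(\eta)=\int_0^1f''(s\eta)\,ds$ for even $f$. We extend them to $s<0$ by Seeley's linear extension operator \cite{Se}. On $\{F=0\}$ we obtain
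\[
G=G^e(X,m(X))+\eta\,G^o(X,m(X)).
\]
For $G=F_t$ we have $G^o(X,0)=(2F_{tt}(X,t_*))^{1/2}$, so $G^o(X,m(X))$ is bounded below. We can therefore express $\eta$ on $\{F=0\}$ as an affine function of $F_t$ with coefficients depending on $X$. Substituting this gives $(ii)$.
\end{proof}

We first solve \eqref{eq-main} near the singular point. There both passages through a point have to be corrected, at all scales.

\begin{proposition}\label{prop-inner}
For every $\varepsilon>0$ there are $\delta>0$ and flat, compactly supported functions $\mu,\phi$ with $|\mu|+|\phi|<\varepsilon$, such that \eqref{eq-main} holds on $S_t\cap\{0<\rho<\delta\}$ for all small $|t|$.
\end{proposition}

\begin{proof}
Let $h(x,t)=(u_0+w)(x-t\be,t)$ and $F=h-\rho$. In this proof $R$ is evaluated at $(x-t\be,t)$, and $\partial$ stands for derivatives in both $x$ and $t$. By \eqref{eq-u0} and Proposition \ref{prop-formal},
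\begin{equation}\label{eq-h}
h\ge cR,\qquad|\partial^ih|\le C_iR^{1-i},\qquad|\partial^iE|\le C_{i,N}R^N\quad\text{for all }i,N,
\end{equation}
since $E=Q[h]-h_t=\calP[u_0+w]$. In particular, $\rho$ is comparable to $R$ on $\{F=0\}$. Equation \eqref{eq-main} reads
\begin{equation}\label{eq-inner}
\mu\,h_t-Dh\cdot D\phi+\partial_\rho\phi=E .
\end{equation}

By Lemma \ref{lemma-U}, the function $q=r^{-1}\partial_ru_0$ is comparable to $R^{-1}$, and $|\partial q|\le CR^{-2}$. We have
\[
h_t=(t-x_1)\,q+\mathcal R,\qquad|\mathcal R|+R\,|\partial\mathcal R|\le CR^{1/2}.
\]
So if $R$ and $|h_t|$ are small, then $|t-x_1|/R$ is small, and $h_{tt}/q$ is close to $1$. Thus there are $c_0>0$ and $R_0\in(0,1/4)$ such that
\begin{equation}\label{eq-fold}
R\le R_0\ \text{ and }\ |h_t|\le c_0\qquad\Longrightarrow\qquad h_{tt}\ge c_0/R .
\end{equation}

\begin{claim}\label{claim-symbols}
There is a $\rho_0>0$ and there are linear maps $G\mapsto G_0,G_1$, which send functions of $(x,t)$ to smooth functions on $\R^3_+$ with bounded support, such that
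\[
G=G_0+h_t\,G_1\quad\text{on }\{F=0,\ |x|\le1/4,\ \rho\le\rho_0\}.
\]
If $s\in\R$ and $|\partial^iG|\le C_iR^{s-i}$ for all $i$, then $|\nabla^iG_0|+|\nabla^iG_1|\le C_i'\rho^{s-i}$ for all $i$.
\end{claim}

To see this, fix $x$ with $|x|\le1/2$. The function $R^2=|x-t\be|^2+a(t)^2$ is convex in $t\in(-1,1)$, so $\{t:R\le R_0\}$ is a compact interval or empty. By \eqref{eq-fold}, $h(x,\cdot)$ has at most one critical point in this interval, and it is a minimum. Let $\rho_0$ be so small that $h>2\rho_0$ wherever $R\ge R_0$. For $\rho\le2\rho_0$ the equation $h(x,t)=\rho$ then has no root, or a double root, or two simple roots at which $h_t$ has opposite signs.

Let $\bar X=(\bar x,\bar\rho)$ be a point for which there is a root. Dilate $x$, $\rho$, $t$ and $F$ by the common factor $\bar\rho^{-1}$. By \eqref{eq-h}, all derivatives of $F$ are then uniformly bounded in a neighborhood of definite size of each root.

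Suppose that $|h_t|\le c_1$ at one of the roots, where $c_1$ is a small constant. By \eqref{eq-fold}, Lemma \ref{lemma-division} applies near this root with uniform constants. By its part $(i)$ and the monotonicity of $h(x,\cdot)$ on both sides of its minimum, all roots over $B'$ lie in $I$. So we obtain the decomposition over a ball of definite size about $\bar X$.

Otherwise there are two roots with $|h_t|>c_1$. Over a ball of definite size they are given by functions $t_\pm(X)$ with uniformly bounded derivatives. Marking values at $t_\pm$ by superscripts, we set
\[
G_1=\frac{G^+-G^-}{h_t^+-h_t^-},\qquad G_0=G^+-h_t^+G_1 .
\]

Over a ball which has no roots we take $G_0=G_1=0$. We scale back and combine the local decompositions by a partition of unity, subordinate to a Whitney cover of $\{|x|\le1/4,\ 0<\rho\le\rho_0\}$ by balls of radius $c\rho$ with $c$ small. This proves the claim.

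We apply the claim to write
\[
Dh=Y_0+h_tY_1,\qquad E=E_0+h_tE_1 .
\]
Here $|\nabla^iY_j|\le C_i\rho^{-i}$, and $E_0$ and $E_1$ are flat. Then \eqref{eq-inner} follows from
\[
\partial_\rho\phi-Y_0\cdot D\phi=E_0,\qquad\mu=Y_1\cdot D\phi+E_1 .
\]
Given $(x,\rho)$, let $\Phi(s)$, $0<s\le\rho$, solve $\Phi'=-Y_0(\Phi,s)$ with $\Phi(\rho)=x$. The first equation is solved by
\[
\phi(x,\rho)=\int_0^\rho E_0(\Phi(s),s)\,ds .
\]
Since $|DY_0|\le C/s$ at height $s$, Gronwall's inequality bounds the first derivatives of $\Phi(s)$ with respect to $(x,\rho)$ by $C(\rho/s)^C$. By induction, for $\rho\le1$ every higher derivative is bounded by a constant times a power of $1/s$. As $E_0$ is flat, $\phi$ is flat, and hence so is $\mu$.

Since $Y_0$ is bounded, both functions have bounded support in $\{\rho\le1\}$. We multiply them by $\chi(\rho/\delta)$, with $\delta$ so small that $|\mu|+|\phi|<\varepsilon$. For small $\delta$ and $|t|$ all points of $S_t\cap\{\rho<\delta\}$ have $|x|\le1/4$, so \eqref{eq-main} holds there.
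\end{proof}

Away from the singular point we may shorten the time interval. Then only points close to $\Gamma$ are passed twice.

\begin{proposition}\label{prop-outer}
Let $F$ be as in Lemma \ref{lemma-outer-fold}, and let $E'$ be a smooth function on $\{F=0\}$ which vanishes for $\rho<\delta$. For every $\varepsilon>0$ there are $\mu,\phi\in C_c^\infty(\R^3_+)$ with $|\mu|+|\phi|<\varepsilon$ such that, for all small $|t|$,
\[
\mu\,F_t-\nabla F\cdot\nabla\phi=E'\quad\text{on }S_t\cap\R^3_+ .
\]
\end{proposition}

\begin{proof}
We remove the error in three steps, and add up the corrections.

\emph{Step 1: near $\Gamma$.} By Lemma \ref{lemma-outer-fold}, $\Gamma$ is a smooth curve. We work near its compact part $\Gamma'=\Gamma\cap\{\rho\ge\delta/4\}$, for small $|t|$. By Lemma \ref{lemma-division} and a partition of unity, on $\{F=0\}$ we have
\[
\nabla F=Y_0+F_tY_1,\qquad E'=E_0+F_tE_1,
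\]
with coefficients depending only on $X$. Multiplying by a cutoff in $\rho$, we may assume that $E_0=E_1=0$ for $\rho<3\delta/4$. At $\Gamma\times\{0\}$ the vector $\partial_t$ is tangent to $\{F=0\}$, so there
\[
Y_0=\nabla F,\qquad Y_1=\nabla F_t/F_{tt}.
\]
The envelope $\Sigma=\{X:\min_tF(X,t)=0\}$ is a smooth surface near $\Gamma'$. It contains $\Gamma'$, and $\nabla F$ is normal to it there. So for any smooth function $b$ on $\Sigma$ we can solve
\[
Y_0\cdot\nabla\phi=-E_0,\qquad\phi|_\Sigma=b\,F_t(\cdot,0)
\]
near $\Gamma'$. With $\mu=Y_1\cdot\nabla\phi+E_1$ the desired equation holds near $\Gamma'$.

Let $Z\ne0$ be the component of $\nabla F_t$ orthogonal to $\nabla F$. On $\Gamma$ we have $\phi=0$ and $\nabla\phi=bZ-E_0\nabla F/|\nabla F|^2$, and therefore
\[
\mu=b\,\frac{|Z|^2}{F_{tt}}-E_0\,\frac{Y_1\cdot\nabla F}{|\nabla F|^2}+E_1 .
\]
We choose $b$ so that this is zero on $\Gamma$, and so that $b=0$ for $\rho<2\delta/3$. In a thin neighborhood of $\Gamma'$ the functions $\mu$ and $\phi$ are then as small as we wish, and they vanish for $\rho<\delta/2$. We multiply them by a cutoff which is supported in this neighborhood and equal to $1$ near $\Gamma'$. The remaining error $E''$ vanishes for small $|t|$ and all $X$ in a neighborhood of $K=\Gamma\cup\{\rho\le\delta/3\}$.

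\emph{Step 2: at time zero.} Extend $E''(\cdot,0)$ from $S_0$ to a function $\tilde E$ which is supported in a thin neighborhood of $S_0$ and vanishes near $K$. Set
\[
\phi=-\tilde E\,F(\cdot,0)\,|\nabla F(\cdot,0)|^{-2}.
\]
This function is as small as we wish, and $-\nabla F\cdot\nabla\phi=E''$ on $S_0$. The remaining error $E'''$ vanishes at $t=0$. It also vanishes for small $|t|$ and all $X$ in an open neighborhood $\mathcal U$ of $K$.

\emph{Step 3: away from $\Gamma$.} On the compact set $S_0\setminus\mathcal U$ we have $F_t\ne0$. So for $X$ near this set there is exactly one small time $t(X)$ with $X\in S_{t(X)}$, and $t(X)$ is smooth. Set $\mu=(E'''/F_t)(X,t(X))$. This function vanishes on $S_0$ and in $\mathcal U$. We multiply it by a cutoff which is equal to $1$ near $S_0\setminus\mathcal U$ and has such thin support that the product is small. For small $|t|$ every point of $S_t$ lies in $\mathcal U$ or in the set where the cutoff is $1$. Hence no error remains.
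\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main1}]
Take $(\mu,\phi)$ from Proposition \ref{prop-inner}, and apply Proposition \ref{prop-outer} to the error which it leaves in \eqref{eq-main}. The sum of the two solutions is flat, compactly supported and as small in $C^0$ as we wish. It solves \eqref{eq-main} on $S_t$ for $t\in[-t_0,0)$, for some $t_0>0$. So the lifts $M_t$ of $S_t$ form a mean curvature flow of closed embedded hypersurfaces in the smooth metric \eqref{eq-metric}.

The mean curvature of $M_t$ in $g$ has absolute value $(1+\mu)^{1/2}|V|$, which is bounded. This is $(i)$.

Away from the origin the flow extends smoothly to $t=0$. By \eqref{eq-h} we have $|A|\le C/R\le C/a$ near the origin. At $x=t\be$ the orbit $S^d$ has radius comparable to $a$, so $|A|\ge c/a$ there. This gives $(ii)$, with $\Lambda=1$.

Near the origin we have $|u(x,t)-\kappa|x||\le C(a+R^{3/2})$. Under parabolic dilation about $(\bO,0)$, both this difference and the translation $t\be$ tend to zero on compact sets. By \eqref{eq-h} the dilated graphs have bounded gradient and converge smoothly away from $x=0$. So the tangent flow is the static cone $\calC$ with multiplicity one. If we dilate instead about $((t_i\be,0),t_i)$ by $1/a(t_i)$, where $t_i\uparrow0$, then the limit is the static hypersurface $\{|y|=U(x)\}$, because $a(t_i+a(t_i)^2s)/a(t_i)\to1$ for every $s$. This is $(iii)$.

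So far $g$ is only $C^0$-close to the Euclidean metric. Let $g_\lambda$ be the metric with coefficients $g_{ij}(\cdot/\lambda)$. Then $\lambda M_{t/\lambda^2}$ is a mean curvature flow in $g_\lambda$ with the properties $(i)$--$(iii)$, where now $\Lambda=\lambda^2$. The $C^0$-distance to the Euclidean metric is unchanged, and the derivatives of $g_\lambda$ of order $1,\dots,k$ tend to zero as $\lambda\to\infty$. We choose $\lambda$ large and translate in time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sharp}]
Place the example for $n=3$ in a large four-torus, and take the product with a flat torus of dimension $n-3$. The tangent flows at the singular points are $\calC\times\R^{n-3}$, where $\calC\subset\R^4$.
\end{proof}

\section{Local singularities in Euclidean space}\label{sec-local}

In this section we prove Theorem \ref{thm-main2}. Of the preceding sections we use only Lemma \ref{lemma-U}, and $u_0$ gets a new meaning. We look for a radial solution $u(r,t)$ of $u_t=Q[u]$. With $z=\log r$, $\theta=\arctan u_r$ and $f=u_t$ the equation becomes
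\begin{equation}\label{eq-side}
u_z=r\tan\theta,\qquad\theta_z=d\,\frac ru-\tan\theta+rf .
\end{equation}
We solve it by iteration, computing $f$ from the previous iterate. To control the loss of time derivatives we use complex times. As time variable we take $\tau$, where
\[
t=-4\tau^{-1/4},\qquad\partial_t=\tau^{5/4}\partial_\tau .
\]
Let $\tau_0$ be large and real, and let $\tau$ range over the disc $\Delta_0=\{|\tau-\tau_0|<c\tau_0\}$, where $c=c(n)\le1/2$ is small. All constants below are independent of $\tau_0$. We integrate \eqref{eq-side} along the path
\[
z(\sigma,\tau)=\begin{cases}\sigma-\tau,&\sigma\le0,\\(\sigma-1)\tau,&0\le\sigma\le1.\end{cases}
\]
For real $\tau$, the function $r=e^z$ runs through $(0,1]$. Put $s=1-\max\{\sigma,0\}$ and $\varrho=e^{-s\re\tau}$, so that $|r|=\varrho\,e^{\min\{\sigma,0\}}$. Along the path $|dz|\le C\,d(\re z)$. Since $\partial_\tau z=-s$, the time derivative of $u$ at fixed $r$ is
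\begin{equation}\label{eq-T}
\mathcal T(u,\theta)=\tau^{5/4}\big(\partial_\tau u+s\,r\tan\theta\big),
\end{equation}
where $\partial_\tau$ is taken at fixed $\sigma$.

For $f=0$ the pair $(p,\theta)$, $p=r/u$, solves the autonomous system
\[
p_z=p(1-p\tan\theta),\qquad\theta_z=d\,p-\tan\theta .
\]
The cone is the equilibrium $(p_*,\theta_*)=(1/\kappa,\arctan\kappa)$, and its eigenvalues are the roots of \eqref{eq-char}. For real $\tau$ we start from the solution $u_0=be^{-\tau}U(re^\tau/b)$, with $b>0$ a small constant. For $\sigma\le0$ the pair $(p_0,\theta_0)$ does not depend on $\tau$, and at $\sigma=0$ it is close to the equilibrium. For $\sigma\geq0$ and complex $\tau$ we continue it along the path. The eigenvalues have real part less than $-1$. So if $b$ and $c$ are small, the continuation exists, is holomorphic in $\tau$, stays close to the equilibrium, and satisfies
\[
|p_0-p_*|+|\theta_0-\theta_*|\le Ce^{-\sigma\re\tau}\qquad(0\le\sigma\le1).
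\]
For $\sigma\le0$, $p_0$ is comparable to $e^\sigma$ and $\theta_0=O(e^\sigma)$. Hence $|u_0|\le C\varrho$. For real $\tau$ we compute $f_0:=\mathcal T(u_0,\theta_0)=\tau^{5/4}u_0(p_0\tan\theta_0-1)$, and this persists for complex $\tau$. Therefore
\begin{equation}\label{eq-f0}
|f_0|\le C|\tau|^{5/4}e^{-\re\tau}\le\epsilon_0:=C\tau_0^{5/4}e^{-\tau_0/2}.
\end{equation}

\begin{lemma}\label{lemma-side}
Let $f(\sigma,\tau)$ be continuous and holomorphic in $\tau$ on a subdisc of $\Delta_0$, and assume that $|f|\le\epsilon$, with $\epsilon$ small. Then \eqref{eq-side} has a unique solution of the form $u=u_0e^v$, $\theta=\theta_0+\psi$ with $|v|+|\psi|\le C\epsilon|r|$. It is holomorphic in $\tau$. If $\tilde f$ is a second such function and $|f-\tilde f|\le\epsilon'|r|^k$, where $k\ge0$, then
\[
|\theta-\tilde\theta|\le\frac{C\epsilon'|r|^{k+1}}{k+1},\qquad|u-\tilde u|\le\frac{C\epsilon'\varrho\,|r|^{k+1}}{(k+1)^2},
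\]
with $C$ independent of $k$.
\end{lemma}

\begin{proof}
The vector $W=(v,\psi)$ has to solve $W_z=\mathsf BW+\mathsf N(W)+(0,rf)$, where $\mathsf N$ is holomorphic and uniformly $O(|W|^2)$, and
\[
\mathsf B=\begin{pmatrix}-p_0\tan\theta_0&p_0\sec^2\theta_0\\-d\,p_0&-\sec^2\theta_0\end{pmatrix}.
\]
Up to an error which is uniformly integrable along the path, $\mathsf B$ equals $\operatorname{diag}(0,-1)$ for $\sigma\le0$, and a constant matrix with characteristic equation \eqref{eq-char} for $\sigma\ge0$. So the forward propagator of $W_z=\mathsf BW$ is uniformly bounded. This remains true if a term of size $O(|r|)$ is added to $\mathsf B$. Along the path we have
\begin{equation}\label{eq-int}
\int_{-\infty}^z|r|^{k+1}|dz|\le\frac{C|r|^{k+1}}{k+1}.
\end{equation}
Hence Duhamel's formula, starting from $\sigma=-\infty$, defines a contraction on the set $\{|W|\le C\epsilon|r|\}$. This gives existence, uniqueness and holomorphic dependence.

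The difference $W-\tilde W$ solves a linear system with matrix $\mathsf B+O(\epsilon|r|)$ and source $(0,r(f-\tilde f))$. By \eqref{eq-int}, $|W-\tilde W|\le C\epsilon'|r|^{k+1}/(k+1)$. The first component has no source, so $|(v-\tilde v)_z|\le C|W-\tilde W|$. A second application of \eqref{eq-int} gives the bound for $u-\tilde u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main2}]
Let $f_{-1}=0$. For $k\ge0$ let $(u_{k+1},\theta_{k+1})$ be the solution of \eqref{eq-side} with source $f_k=\mathcal T(u_k,\theta_k)$. Let $\Delta_{k+1}$ be obtained from $\Delta_k$ by reducing the radius by $\delta_k=\frac14c\tau_0(k+1)^{-3/2}$. These discs contain a common neighborhood of $\tau_0$. We show by induction that
\begin{equation}\label{eq-iter}
|f_k-f_{k-1}|\le\epsilon_k|r|^k\ \text{ on }\Delta_k,\qquad\text{where }\epsilon_k=\epsilon_0\,\frac{(C_1\tau_0^{1/4})^k}{\sqrt{k!}} .
\end{equation}
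For $k=0$ this is \eqref{eq-f0}. By the Cauchy--Schwarz inequality,
\[
\sum_k\epsilon_k\le2\epsilon_0\exp\big(C_1^2\tau_0^{1/2}\big)\le e^{-\tau_0/4}
\]
for large $\tau_0$, so Lemma \ref{lemma-side} applies at every step.

Assume \eqref{eq-iter} up to the index $k$, and let $\tau\in\Delta_{k+1}$. On the disc of radius $\delta_k$ about $\tau$, the quantity $\varrho|r|^{k+1}$ exceeds its value at $\tau$ by at most the factor $e^{(k+2)s\delta_k}$. This factor is at most $1/\varrho$, since $(k+2)\delta_k\le\re\tau$. Lemma \ref{lemma-side} and Cauchy's estimate give
\[
|\partial_\tau(u_{k+1}-u_k)|\le\frac{C\epsilon_k|r|^{k+1}}{(k+1)^2\,\delta_k}\le\frac{C\epsilon_k|r|^{k+1}}{\tau_0\sqrt{k+1}} .
\]
Since $s|r|\le s\varrho\le1/\re\tau$, we also have
\[
s|r|\,|\tan\theta_{k+1}-\tan\theta_k|\le\frac{C\epsilon_k|r|^{k+1}}{\tau_0(k+1)} .
\]
In view of \eqref{eq-T}, this proves \eqref{eq-iter} for $k+1$, if $C_1$ is large.

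The iterates therefore converge to a solution $(u,\theta)$ of \eqref{eq-side} with $f=\mathcal T(u,\theta)$. They do not depend on the choice of $\tau_0$, and they are real for real $\tau$. We obtain a classical solution of $u_t=Q[u]$ for $0<r<1$ and $t<0$ close to $0$, with
\[
|u_t|\le e^{-\tau/4},\qquad|u/u_0-1|+|\theta-\theta_0|\le Ce^{-\tau/4}\,r,\qquad\tau=(4/t)^4 .
\]
In particular $u$ is positive and $u_r$ is bounded. Locally uniformly in $t<0$ we have $u_r=O(r)$ at the axis, and by the equation $u_{rr}$ is bounded there. Hence $u(|x|,t)$ is a strong solution of a uniformly parabolic equation across $x=0$, and it is smooth.

As $t\uparrow0$ we have $u\to\kappa r$, $u_r\to\kappa$ and $u_t\to0$, locally uniformly in $r>0$. Setting $u=\kappa r$ for $t\ge0$ thus gives a classical solution on $0<r<1$, which is smooth by interior regularity. So the flow $M_t=\{|y|=u(|x|,t)\}\cap B$ extends smoothly to $t=0$ away from the origin, and $|H|\le|u_t|\to0$. Finally, $|u-\kappa r|\le Ce^{-\tau/4}$ vanishes to infinite order at $t=0$. Together with the gradient bound and interior regularity, this shows that the tangent flow at the origin is the static cone $\calC$ with multiplicity one. A translation in time completes the proof.
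\end{proof}

\end{document}
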